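\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\Htil}{\widetilde{H}}
\newcommand{\defname}[1]{{\bfseries\itshape #1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rea}{Re}

\begin{document}

\title{A negatively pinched K\"ahler surface that is not a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a complete, simply connected K\"ahler surface whose sectional curvature lies between two negative constants and on which every holomorphic $2$-form of bounded length has a zero. This surface is not biholomorphic to a bounded domain.
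\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler manifold $(M,g)$ of complex dimension $n$ is called \defname{negatively pinched} if its sectional curvatures lie between two negative constants. We say that $M$ has \defname{bounded holomorphic coordinates} if there is a bounded holomorphic map $M\to\bC^n$ whose Jacobian determinant vanishes nowhere. Every manifold biholomorphic to a bounded domain in $\bC^n$ has this property.

A complete, simply connected, negatively pinched Riemann surface is the disc. In higher dimensions one cannot expect the ball, even for the universal cover of a compact surface \cite{MS}. It was conjectured instead that a complete, simply connected, negatively pinched K\"ahler manifold is biholomorphic to a bounded domain. The problem goes back at least to the 1970s; see \cite[p.~225]{SY}, \cite[Problem 38]{Yau}, and the introduction of \cite{WY}.

A good deal of evidence pointed toward the conjecture. Such a manifold is Stein, and Greene and Wu \cite{GW} proved that it has a complete Bergman metric. Wu and Yau \cite{WY} showed that its Bergman, Kobayashi, and K\"ahler--Einstein metrics are all uniformly equivalent to $g$. For results under additional hypotheses on the curvature at infinity, see \cite{Bland,SV}.

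In September 2026, however, a preprint of OpenAI \cite{OA1} gave a counterexample of complex dimension three, namely a negatively pinched contractible domain without bounded holomorphic coordinates. A companion preprint \cite{OA2} gives an example in a large dimension, with curvature at most $-1$ but unbounded below, on which every bounded holomorphic function is constant. Neither is a surface. To our knowledge the case $n=2$, the first in which the conjecture goes beyond classical uniformization, has remained open.

Here we settle that case.

\begin{maintheorem}\label{thm:main}
There is a complete, simply connected, negatively pinched K\"ahler surface $(M,g)$ on which every holomorphic $2$-form of bounded length has a zero. Consequently $M$ has no bounded holomorphic coordinates, and every square-integrable holomorphic $2$-form on $M$ has a zero. In particular, $M$ is not biholomorphic to a bounded domain in $\bC^2$, nor to a domain of finite volume.
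\end{maintheorem}

The curvature of our example is in fact very strongly negative in the sense of Siu \cite{Siu}. The ratio of the pinching constants is enormous, and we do not decide whether $M$ carries a nonconstant bounded holomorphic function.

The proof loosely resembles the argument by which Bahuaud and Lee \cite{BL} obtained a Poincar\'e--Einstein metric with quadratic curvature decay and no $C^2$ compactification. They begin with a singular datum and regularize it by a group convolution, a device from \cite{AILS}, so that the interior metric is uniformly controlled in M\"obius charts. An invariant then shows that no change of coordinates removes the singularity. Our singular datum is a curvature form on the disc with a large atom at each point of a net. We smooth the atoms by convolution over the M\"obius group and extend the result to a negatively pinched metric on a disc bundle. Since we have only an inequality to satisfy, the inverse function theorem used in \cite{BL} is not needed. Our invariant is the length of a holomorphic $2$-form without zeros.

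Harnack's inequality shows that near some atom this length must be very large. A single bundle produces only a finite amplification. The main new step is therefore to make the fiber over each atom the zero section of another copy of the bundle, and to repeat this indefinitely. If the atoms have mass $m$ and are smoothed at scale $\delta$, each repetition gains a factor of about $\delta^{-m}$. Keeping the curvature negative costs a factor $\delta^{-C}$, with $C$ independent of $m$. For large $m$ the gain exceeds the cost.

Several ingredients come from elsewhere. The metrics on disc bundles are given by Calabi's ansatz \cite{Calabi}, and their curvature is treated in the manner of \cite{MS}. Hartogs domains whose weight has poles along a thick sequence in the disc go back to Sibony \cite{Sibony}. Testing the conjecture against the Jacobian of a bounded map is the approach of \cite{OA1}. As we recall it, that example is also a disc bundle, over a two-dimensional base, with the Jacobian examined along the zero section. We claim no novelty for these ideas.

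Section \ref{sec:prelim} fixes conventions and records three elementary estimates. Section \ref{sec:extend} extends data on the disc to a K\"ahler metric on a disc bundle and gives a criterion for negative curvature. In Section \ref{sec:family} we apply the criterion to the regularized atoms, and in Section \ref{sec:glue} we glue copies of the resulting bundle along a tree. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

\section{Analytic preliminaries}\label{sec:prelim}

\subsection{Curvature}
We write $\ddb\Phi$ for the symmetric form $\sum\Phi_{i\bar j}\,dz^i d\bar z^j$, subscripts denoting partial derivatives. The curvature of a K\"ahler metric $g=\ddb\Phi$ is
\begin{equation}\label{eq:curv}
R_{i\bar jk\bar l}=-\Phi_{i\bar jk\bar l}+\sum g^{p\bar q}\,\Phi_{ik\bar q}\,\Phi_{\bar j\bar lp}.
\end{equation}
In a unitary frame, define a quadratic form on Hermitian matrices by
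\[
Q(S)=-\sum R_{i\bar jk\bar l}\,S_{ij}S_{kl}.
\]
If $X,Y$ are orthonormal real vectors with complex components $X^i,Y^i$, then their plane has sectional curvature $-\frac12Q(S)$, where
\[
S_{ij}=\sqrt{-1}\,\big(X^i\overline{Y^j}-Y^i\overline{X^j}\big),\qquad 2\le|S|^2\le4 .
\]
Call $g$ \defname{strongly pinched} if there are constants $c,c'>0$ with $c|S|^2\le Q(S)\le c'|S|^2$ at all points and for all Hermitian $S$. Such a metric is negatively pinched and has very strongly negative curvature.

The length of a $2$-form is normalized by $|F\,dz^1\wedge dz^2|_g^2=|F|^2/\det(g_{i\bar j})$.

\begin{lemma}\label{lem:bounded}
Let $M$ be a complete, simply connected, negatively pinched K\"ahler surface. A holomorphic $2$-form $\Omega$ on $M$ has bounded length if it is square-integrable, or if $\Omega=df_1\wedge df_2$ with $f_1,f_2$ bounded and holomorphic.
\end{lemma}

\begin{proof}
The Bochner formula gives $\Delta|\Omega|^2\ge-c|\Omega|^2$ for some constant $c$. The curvature is bounded and unit balls have at least Euclidean volume, so the mean value inequality bounds $\sup|\Omega|$ by a multiple of $\|\Omega\|_{L^2}$. For the second case, recall that a bounded harmonic function on a complete manifold with Ricci curvature bounded below has bounded gradient \cite{CY}.
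\end{proof}

\subsection{M\"obius charts}
On the unit disc $\bD$ put
\[
\varphi_0=-\log(1-|z|^2),\qquad \lambda=(\varphi_0)_{z\bar z}=(1-|z|^2)^{-2}.
\]
The Poincar\'e metric $\lambda|dz|^2$ has curvature $-4$, and $(\log\lambda)_{z\bar z}=2\lambda$. Distances in $\bD$ refer to this metric, and $r$ denotes the distance from $0$. Thus $\varphi_0=2\log\cosh r\le2r$. The \defname{M\"obius coordinate} centered at $a\in\bD$ is
\[
\zeta_a=\frac{z-a}{1-\bar az}.
\]
For a function $f$, the quantities $f_{z\bar z}/\lambda$ and $|f_z|^2/\lambda$ may be computed in any M\"obius coordinate.

\begin{lemma}\label{lem:harnack}
There is an absolute constant $C_0$ with the following property. If $f\ge0$ is smooth on $\bD$ and $|f_{z\bar z}|\le K\lambda$, then $f(z_2)\le C_0(f(z_1)+K)$ whenever $z_1$ and $z_2$ are at distance at most $2$.
\end{lemma}

\begin{proof}
We may assume $z_1=0$. Let $f_0\ge0$ be the harmonic function on $\{r\le3\}$ with the same boundary values as $f$. Comparison with $\pm K\varphi_0$ gives $|f-f_0|\le6K$. Now apply Harnack's inequality to $f_0$.
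\end{proof}

Let $\bB$ be the unit ball in $\bC^2$, with coordinates $(Z,W)$ and metric
\[
g_\bB=-\ddb\log(1-|Z|^2-|W|^2).
\]
For this metric $Q(S)=(\tr S)^2+|S|^2$. We set
\[
\varrho=1-|Z|^2 ,
\]
so that $|W|^2<\varrho$ on $\bB$, and the sets $\{\varrho<\eta\}$ shrink to the circle $\{|Z|=1,\ W=0\}$ as $\eta\to0$. The projection $Z\colon\bB\to\bD$ does not increase distances, so
\begin{equation}\label{eq:gradrho}
|d\log\varrho|_{g_\bB}\le2 .
\end{equation}
The next lemma says that $\varrho$ and $|W|^2$ are small near this circle when measured in M\"obius charts of the ball.

\begin{lemma}\label{lem:small}
Let $\eta>0$, and let $\Psi$ be an automorphism of $\bB$ with $\varrho(\Psi(0))\le3\eta$. Then all derivatives of $\varrho\circ\Psi$ and $|W\circ\Psi|^2$ at $0$ of orders $0,\dots,4$ are bounded by $C\eta$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Put $a=Z(\Psi(0))$. On the Euclidean ball of radius $1/2$, the Schwarz lemma gives $|\zeta_a(Z\circ\Psi)|\le1/2$, and hence $|Z\circ\Psi-a|\le1-|a|^2\le3\eta$. It follows that $|W\circ\Psi|^2<\varrho\circ\Psi\le9\eta$ there. By the Cauchy estimates, the derivatives at $0$ of $Z\circ\Psi-a$ are $O(\eta)$ and those of $W\circ\Psi$ are $O(\eta^{1/2})$. The product rule finishes the proof.
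\end{proof}

\section{An extension result}\label{sec:extend}

Let $b$ and $\theta$ be smooth positive functions on $\bD$, and choose a smooth real function $\varphi$ on $\bD$ with $\varphi_{z\bar z}=\theta$. Define
\begin{equation}\label{eq:G}
\begin{gathered}
t=|w|^2e^{\varphi(z)},\qquad G=\{(z,w)\in\bD\times\bC: t<1\},\\
g_G=b\,|dz|^2-\ddb\log(1-t).
\end{gathered}
\end{equation}
Along the zero section we have $g_G=b|dz|^2+e^\varphi|dw|^2$. The choice $b=\theta=\lambda$, $\varphi=\varphi_0$ gives $(\bB,g_\bB)$.

The curvature of $g_G$ is governed by four functions on $\bD$:
\[
\ell=\frac\theta b,\qquad
\sigma^2=\frac{|(\log\ell)_z|^2}{b},\qquad
\kappa=\frac{(\log b)_{z\bar z}}{b},\qquad
\kappa'=\frac{(\log\theta)_{z\bar z}}{b}.
\]
For $0\le x\le1$ write $y=1-x$, and put
\begin{equation}\label{eq:E}
E(z,x)=y^2\big(\kappa-\tfrac12\ell^2-\ell\sigma^2\big)+xy\,\kappa'+\tfrac32x^3 .
\end{equation}

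\begin{prop}\label{prop:extend}
Suppose that $b\ge\lambda$, that $\ell$, $1/\ell$, $\sigma^2$, $\kappa$, $\kappa'$ are bounded, and that $E$ has a positive lower bound on $\bD\times[0,1]$. Then $g_G$ is a complete, strongly pinched K\"ahler metric on $G$.
\end{prop}

\begin{proof}
Away from the zero section use $\xi=\log w$ as a local coordinate. Put $s=\log t=\xi+\bar\xi+\varphi$ and $f(s)=-\log(1-e^s)$. With $\tau=t/(1-t)$ and $\Theta=\tau(1+\tau)$ we have
\[
f'=\tau,\qquad f''=\Theta,\qquad f'''=\Theta(1+2\tau),\qquad f''''=\Theta(1+2\tau)^2+2\Theta^2 .
\]
Therefore
\[
g_G=P\,|dz|^2+\Theta\,|d\xi+\varphi_z\,dz|^2,\qquad P=b+\tau\theta .
\]
This is a K\"ahler metric. It dominates $\lambda|dz|^2$, and $|\partial f|^2=\tau^2/\Theta\le1$. Hence $r+f$ is a proper Lipschitz function on $G$, and $g_G$ is complete.

By continuity it suffices to estimate the curvature at a point with $w\ne0$. After multiplying $w$ by the exponential of a polynomial in $z$, we may assume that $\varphi_z=\varphi_{zz}=0$ at this point. Let $\Phi$ be a local potential for $g_G$. In what follows, derivatives of $P$ are taken with $\tau$ held fixed. Up to symmetry and conjugation, the only third and fourth derivatives in \eqref{eq:curv} that can be nonzero at the point are
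\begin{gather*}
\Phi_{zz\bar z}=P_z,\qquad \Phi_{z\xi\bar z}=\Theta\theta,\qquad \Phi_{\xi\xi\bar\xi}=f''',\\
\Phi_{z\bar zz\bar z}=P_{z\bar z}+2\Theta\theta^2,\qquad
\Phi_{z\bar zz\bar\xi}=\Theta\theta_z,\qquad
\Phi_{z\bar z\xi\bar\xi}=f'''\theta,\qquad
\Phi_{\xi\bar\xi\xi\bar\xi}=f'''' .
\end{gather*}
Consequently $R_{z\bar\xi z\bar\xi}=R_{z\bar\xi\xi\bar\xi}=0$, and
\begin{align*}
R_{z\bar zz\bar z}&=-P(\log P)_{z\bar z}-2\Theta\theta^2, &
R_{\xi\bar\xi\xi\bar\xi}&=-2\Theta^2,\\
R_{z\bar z\xi\bar\xi}&=-\Theta\theta(1+2\tau)+\Theta^2\theta^2/P, &
R_{z\bar zz\bar\xi}&=-\Theta\,b\,\theta\,(\log\ell)_z/P .
\end{align*}

Now put $x=\tau\theta/P$, so that $y=b/P$. Then $\theta/P=\ell y$ and $\Theta\theta^2/P^2=x(x+\ell y)$. Moreover
\[
(\log P)_{z\bar z}=y(\log b)_{z\bar z}+x(\log\theta)_{z\bar z}+xy\,|(\log\ell)_z|^2 .
\]
In the unitary frame $e_1=P^{-1/2}\partial_z$, $e_2=\Theta^{-1/2}\partial_\xi$, we thus have $R_{2\bar22\bar2}=-2$ and
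\begin{align*}
\alpha&:=-R_{1\bar11\bar1}=y^2\kappa+xy\kappa'+xy^2\sigma^2+2x(x+\ell y),\\
\beta&:=-R_{1\bar12\bar2}=\ell y^2+x(1+y),\\
\mu^2&:=|R_{1\bar11\bar2}|^2=x(x+\ell y)\,y^3\sigma^2 .
\end{align*}
These quantities are bounded, which gives the upper bound for $Q$. Also $\beta\ge\ell y^2+x$ has a positive lower bound. Completing squares, we find
\begin{align*}
Q(S)&\ge\alpha S_{11}^2+2S_{22}^2+2\beta S_{11}S_{22}+2\beta|S_{12}|^2-4\mu|S_{11}||S_{12}|\\
&=2\Big(S_{22}+\frac\beta2S_{11}\Big)^2+2\beta\Big(|S_{12}|-\frac\mu\beta|S_{11}|\Big)^2
+\Big(\alpha-\frac{\beta^2}2-\frac{2\mu^2}\beta\Big)S_{11}^2 .
\end{align*}
It remains only to show that the last coefficient is at least $E$.

Since $2y(x+\ell y)=\beta+\ell y^2-x^2$ and $\beta\ge x$, we have
\[
\frac{2\mu^2}{\beta}=xy^2\sigma^2\,\frac{\beta+\ell y^2-x^2}{\beta}\le xy^2\sigma^2+\ell y^2\sigma^2 .
\]
Expanding $\beta^2$ gives
\[
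2x(x+\ell y)-\tfrac12\beta^2=\tfrac12x^3(3+y)+\ell x^2y(2+y)-\tfrac12\ell^2y^4\ge\tfrac32x^3-\tfrac12\ell^2y^2 .
\]
Together these show that $\alpha-\beta^2/2-2\mu^2/\beta\ge E$.
\end{proof}

\section{A family of disc bundles}\label{sec:family}

Fix a smooth radial function $\chi\colon\bC\to[0,1]$ that is compactly supported in $\bD$ and equal to $1$ on $\{|z|\le3/4\}$. We choose it so that
\begin{equation}\label{eq:m}
m:=\frac1\pi\int_\bD\chi\lambda\,d\mathcal{A}\ \ge\ 210\,C_0+3,
\end{equation}
where $d\mathcal{A}$ is Euclidean area and $C_0$ is the constant of Lemma \ref{lem:harnack}. This is possible because the Poincar\'e disc has infinite area.

The family depends on a parameter $0<\delta<1/16$. It will be taken small in a way that depends only on $\chi$. Set
\begin{equation}\label{eq:param}
N=\delta^{-7},\qquad \Lambda=\delta^{-22},\qquad \eta=\delta^{23},\qquad L=70\log(1/\delta).
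\end{equation}
It is essential that the exponents here do not depend on $m$.

Let $A$ be a maximal subset of $\{r\ge L\}$ whose points are at mutual distance at least $1$. Every point of $\{r\ge L-1\}$ is within distance $2$ of $A$. The discs $\{|\zeta_a|\le1/4\}$, $a\in A$, are disjoint, form a locally finite family, and lie in $\{r>L-1\}$.

Define a nonnegative radial kernel, supported in $\{|\zeta|<\delta\}$, by
\[
k(\zeta)=\chi(\zeta/\delta)\left(\frac{\delta^{-2}\lambda(\zeta/\delta)}{\lambda(\zeta)}-1\right),
\]
and put
\begin{equation}\label{eq:theta}
\theta=\lambda\Big(1+\sum_{a\in A}k\circ\zeta_a\Big).
\end{equation}
The sum is the convolution, over the M\"obius group, of $k$ with the counting measure of $A$. The shape of $k$ is chosen so that near each $a\in A$ the form $\theta|dz|^2$ is exactly the Poincar\'e metric of the small disc $\{|\zeta_a|<\delta\}$.

For $j\le2$, the derivatives of $k$ of order $j$ are bounded by $C_\chi\delta^{-2-j}$, where $C_\chi$ depends only on $\chi$. Since $\theta/\lambda\ge1$, it follows that for small $\delta$,
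\begin{equation}\label{eq:N}
1\le\frac\theta\lambda\le N,\qquad
\frac{|(\log(\theta/\lambda))_z|^2}{\lambda}\le N,\qquad
\frac{|(\log\theta)_{z\bar z}|}{\lambda}\le N .
\end{equation}

Next choose a smooth function $h(r)$ such that
\begin{gather*}
h=0\ \text{ for } r\le\log(1/\eta),\qquad h=\log\Lambda\ \text{ for } r\ge L-1,\\
0\le h'\le\tfrac12,\qquad |h''|\le\tfrac12 .
\end{gather*}
There is room for this, because $L-1-\log(1/\eta)\ge2\log\Lambda+3$. Put $b=e^h\lambda$, choose $\varphi$ with $\varphi_{z\bar z}=\theta$, and define $(G,g_G)$ by \eqref{eq:G}.

\begin{lemma}\label{lem:Gpinched}
For small $\delta$, the metric $g_G$ is complete and strongly pinched.
\end{lemma}

\begin{proof}
We check the hypotheses of Proposition \ref{prop:extend}. We have $b\ge\lambda$, and the boundedness conditions follow from \eqref{eq:N} and the bounds on $h$.

On $\{r\le L-1\}$ we have $\theta=\lambda$ and $\ell=e^{-h}\in[\Lambda^{-1},1]$. Also
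\[
\frac{|h_z|^2}\lambda=\frac{(h')^2}4\le\frac1{16},\qquad
\frac{h_{z\bar z}}\lambda=\frac{h''+2\coth(2r)\,h'}4\ge-\frac18 .
\]
Hence $\kappa\ge\frac{15}8\ell$, $\sigma^2\le\frac1{16}\ell$, and $\kappa'=2\ell$. This gives $E\ge y^2/\Lambda+\frac32x^3$, which has a positive lower bound.

On $\{r\ge L-1\}$ we have $b=\Lambda\lambda$ and $\kappa=2/\Lambda$. By \eqref{eq:N}, each of $\ell$, $\sigma^2$, $|\kappa'|$ is at most $N/\Lambda$. Since $\Lambda\ge16N^3$, we obtain
\[
E\ge\frac{y^2-Nxy}{\Lambda}+\frac32x^3 .
\]
If $x\le1/(4N)$, the first term is at least $1/(4\Lambda)$. If $x\ge1/(4N)$, then $Nx/\Lambda\le x^3$, and so $E\ge\frac12(4N)^{-3}$.
\end{proof}

The bundle $G$ contains pieces of the ball in two different ways.

First, on the disc $\{1-|z|^2>\eta\}$ we have $r<\log(1/\eta)$, so $b=\theta=\lambda$. There $\varphi=\varphi_0+2\Rea p_0$ with $p_0$ holomorphic. In the coordinates
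\[
Z=z,\qquad W=we^{p_0(z)}
\]
we have $t=|W|^2/(1-|Z|^2)$. These coordinates define a holomorphic isometry
\[
\iota_0\colon\big(\{\varrho>\eta\},g_\bB\big)\longrightarrow(G,g_G)
\]
onto the part of $G$ over that disc.

Second, let $a\in A$. On the disc $\{|\zeta_a|<\delta/2\}$, the coordinate $W=\zeta_a/\delta$ satisfies $\theta|dz|^2=\lambda(W)|dW|^2$. So $\varphi=\varphi_0(W)+2\Rea p_a$ there, with $p_a$ holomorphic. In the coordinates
\begin{equation}\label{eq:iota-a}
Z=we^{p_a(z)},\qquad W=\zeta_a(z)/\delta
\end{equation}
we have $t=|Z|^2/(1-|W|^2)$. They define a biholomorphism $\iota_a$ from
\[
\cT=\{(Z,W)\in\bB:|W|<1/2\}
\]
onto the part of $G$ over this disc. Note that the roles of the variables have been exchanged: $\iota_0$ maps $\{W=0\}$ into the zero section, while $\iota_a$ maps it onto the fiber over $a$. Since $b=\Lambda\lambda$ near $a$, we have
\begin{equation}\label{eq:u}
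\iota_a^*g_G=g_\bB+\ddb u,\qquad u=\log(1-|W|^2)-\Lambda\log(1-\delta^2|W|^2).
\end{equation}

We now remove $u$ near the boundary circle of each of these fibers. Fix a smooth function $\psi\colon\mathbb{R}\to[0,1]$ with $\psi=0$ on $(-\infty,2]$ and $\psi=1$ on $[3,\infty)$. Define $g'$ by
\begin{equation}\label{eq:gprime}
\iota_a^*g'=g_\bB+\ddb\big(\psi(\varrho/\eta)\,u\big)\qquad(a\in A),
\end{equation}
and by $g'=g_G$ elsewhere. The change takes place in the sets $\iota_a\{\varrho\le3\eta\}$. These are closed in $G$, disjoint, and locally finite, so $g'$ is smooth.

\begin{prop}\label{prop:block}
For small $\delta$, $g'$ is a complete, strongly pinched K\"ahler metric on $G$. It satisfies $\iota_0^*g'=g_\bB$ on $\{\varrho>\eta\}$, and $\iota_a^*g'=g_\bB$ on $\{\varrho<2\eta\}$ for each $a\in A$.
\end{prop}

\begin{proof}
The last sentence is clear from the construction. Write $u=U(|W|^2)$. Then $U(0)=0$, and the first four derivatives of $U$ on $[0,1/4]$ are $O(\Lambda)$. Let $\Psi$ be an automorphism of $\bB$ with $\varrho(\Psi(0))\le3\eta$. By Lemma \ref{lem:small}, the pullbacks by $\Psi$ of $u$ and of $\psi(\varrho/\eta)u$ have derivatives at $0$ of order at most four bounded by $C\Lambda\eta=C\delta$.

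Thus at every point of $\{\varrho\le3\eta\}$, in a M\"obius chart centered there, the $2$-jets of $\iota_a^*g_G$ and $\iota_a^*g'$ are within $C\delta$ of that of $g_\bB$. For small $\delta$ it follows that $\frac12g_G\le g'\le2g_G$, and that the form $Q$ of $g'$ satisfies $\frac12|S|^2\le Q(S)\le4|S|^2$ at these points. At all other points Lemma \ref{lem:Gpinched} applies.
\end{proof}

\section{A tree of disc bundles}\label{sec:glue}

Define open subsets of $G$ by
\[
G_0=G\smallsetminus\bigcup_{a\in A}\iota_a\{\varrho\le\eta\},\qquad
G_1=G_0\smallsetminus\iota_0\{\varrho\ge2\eta\},
\]
and let $\cC=\{\eta<\varrho<2\eta\}\subset\cT$. The collars $\iota_0(\cC)$ and $\iota_a(\cC)$, $a\in A$, are disjoint subsets of $G_1$.

For each finite word $v$ in the alphabet $A$, take a manifold $M_v$, which is a copy of $G_0$ if $v$ is empty and a copy of $G_1$ otherwise. For every word $v$, every $a\in A$, and every $c\in\cC$, identify
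\[
\iota_a(c)\in M_v\quad\text{with}\quad\iota_0(c)\in M_{va}.
\]
Call the quotient $M$. The collar is attached to the rest of $M_v$ along $\varrho=2\eta$, and to the rest of $M_{va}$ along $\varrho=\eta$, so $M$ is Hausdorff. It is therefore a connected complex surface. By Proposition \ref{prop:block} the identifications are isometries, and $g'$ induces a strongly pinched K\"ahler metric $g$ on $M$.

\begin{prop}\label{prop:M}
The surface $(M,g)$ is complete and simply connected.
\end{prop}

\begin{proof}
Define the core of $M_v$ by deleting the sets $\iota_a\{\varrho<\frac32\eta\}$ and, if $v$ is nonempty, the set $\iota_0\{\varrho>\frac32\eta\}$. The cores cover $M$. A path in $G$ that starts in the core and leaves $M_v$ must cross half of a collar. By \eqref{eq:gradrho}, its $g'$-length is at least $\frac12\log\frac43>\frac1{10}$. Since $g'$ is complete, the closed $g'$-ball of radius $\frac1{10}$ about a point of the core is a compact subset of $M_v$. Hence all closed balls of radius $\frac1{20}$ in $M$ are compact, and $M$ is complete.

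Each fiber of $G_0\to\bD$ is a disc centered at $w=0$, as one sees from \eqref{eq:iota-a}. So $G_0$, $G_1$, and $\iota_0(\cC)$ deformation retract onto their zero sections, which are respectively
\[
\bD,\qquad\{0<1-|z|^2<2\eta\},\qquad\{\eta<1-|z|^2<2\eta\}.
\]
Thus $G_0$ is simply connected, and $\iota_0\colon\cC\to G_1$ is a homotopy equivalence. Consider a finite set of words that contains every initial segment of each of its members. Adding one word at a time and using van Kampen's theorem, we see that the union of the corresponding $M_v$ is simply connected. Every loop in $M$ lies in such a union.
\end{proof}

Although the central part of $G$ is missing from $G_1$, the whole zero section survives in $M$, because the missing part is supplied by a fiber of the preceding bundle. More precisely, for each word we define a local biholomorphism into $M$ from a neighborhood of the zero section of $G$. For the empty word, $j_\emptyset$ is the identification $G_0\to M_\emptyset$. For a word $va$, set
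\[
j_{va}=
\begin{cases}
\text{the identification } G_1\to M_{va} & \text{on } G_1,\\
\iota_a\circ\iota_0^{-1},\ \text{with values in } M_v, & \text{on } \iota_0\big(\cT\cap\{\varrho>\eta\}\big).
\end{cases}
\]
The two domains cover the zero section. They intersect in $\iota_0(\cC)$, where the two formulas agree by the definition of $M$.

Along the zero section we use the reference metric
\[
\gamma=\lambda|dz|^2+e^\varphi|dw|^2 .
\]
It agrees with $g_G$ where $1-|z|^2>\eta$, so $\iota_0^*\gamma=g_\bB$ along $\{W=0\}$.

\begin{lemma}\label{lem:ref}
For every word $v$ we have $j_v^*g\le\Lambda\gamma$ along the zero section.
\end{lemma}

\begin{proof}
Where $j_v$ is the identification with $M_v$, we have $j_v^*g=b|dz|^2+e^\varphi|dw|^2$, and $b\le\Lambda\lambda$. On the remaining part, \eqref{eq:u} and \eqref{eq:gprime} show that along $\{W=0\}$,
\[
\iota_0^*j_v^*g=g_\bB+\psi(\varrho/\eta)(\Lambda\delta^2-1)|dW|^2\le\Lambda g_\bB .\qedhere
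\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We have shown that for small $\delta$ the surface $(M,g)$ is complete, simply connected, and negatively pinched. Suppose that $\Omega$ is a holomorphic $2$-form on $M$ with bounded length and no zeros. We will derive an upper bound for $\log(1/\delta)$ that depends only on $m$.

For each word $v$, write $j_v^*\Omega=F_v(z)\,dz\wedge dw$ along the zero section. Then $F_v$ is a holomorphic function on $\bD$ without zeros. Define
\[
H_v=-\log|j_v^*\Omega|_\gamma^2=\log\lambda+\varphi-\log|F_v|^2 .
\]

\begin{lemma}\label{lem:H}
The functions $H_v$ have the following properties.
\begin{enumerate}
\item They have a common lower bound.
\item $(H_v)_{z\bar z}=2\lambda+\theta$.
\item $H_{va}(0)=H_v(a)+2\log(1/\delta)$ for every $a\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lem:ref} gives $e^{-H_v}\le\Lambda^2\sup|\Omega|_g^2$, which proves (1). Part (2) holds because $\log|F_v|^2$ is harmonic.

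For (3), note that $j_{va}(0,0)$ is the point $\iota_a(0,0)=(a,0)$ of $M_v$, and that $j_v$ is the identification with $M_v$ near $(a,0)$. Since $\iota_0^*\gamma=g_\bB$ at the origin, $e^{-H_{va}(0)}$ is the squared length of $\iota_a^*\Omega$ at the origin with respect to $g_\bB$. By \eqref{eq:iota-a}, at this point
\[
g_\bB=|dZ|^2+|dW|^2=e^{\varphi(a)}|dw|^2+\delta^{-2}\lambda(a)|dz|^2 .
\]
Hence $e^{-H_{va}(0)}=\delta^2e^{-H_v(a)}$.
\end{proof}

We next separate the contribution of the atoms. Put $\nu=k\lambda$ and $m_\delta=\frac1\pi\int\nu\,d\mathcal{A}$. By \eqref{eq:m} and the definition of $k$, we have $m-1\le m_\delta\le m$. The potential
\[
\Pi(\zeta)=\frac1\pi\int\log|\zeta-\zeta'|^2\,\nu(\zeta')\,d\mathcal{A}(\zeta')
\]
satisfies $\Pi_{\zeta\bar\zeta}=\nu$ and is nonpositive on $\{|\zeta|\le1/4\}$. Since $\nu$ is radial and supported in $\{|\zeta|<\delta\}$, we have $\Pi=m_\delta\log|\zeta|^2$ for $|\zeta|\ge\delta$, and $\Pi(0)\le m_\delta\log\delta^2$.

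Let $q$ be the product of $\Pi$ with a fixed smooth cutoff that takes values in $[0,1]$, equals $1$ on $\{|\zeta|\le1/8\}$, and is supported in $\{|\zeta|<1/4\}$. Then, with $C$ an absolute constant,
\begin{equation}\label{eq:q}
q\le0,\qquad q(0)\le-2(m-1)\log(1/\delta),\qquad |q_{\zeta\bar\zeta}-\nu|\le Cm .
\end{equation}
Define
\[
\Htil_v=H_v-\sum_{a\in A}q\circ\zeta_a\ \ge\ H_v .
\]
By \eqref{eq:theta}, \eqref{eq:q}, and Lemma \ref{lem:H}(2), there is an absolute constant $C_1$ such that
\begin{equation}\label{eq:lap}
|(\Htil_v)_{z\bar z}|\le C_1m\lambda\quad\text{on }\bD .
\end{equation}
On $\{r\le L-1\}$ we have $\Htil_v=H_v$, and $\Htil_v-3\varphi_0$ is harmonic there.

By Lemma \ref{lem:H}(1), the number
\[
I=\inf_v\,\inf_{\bD}\Htil_v
\]
is finite. Choose a word $v$ and a point $z_0$ with $\Htil_v(z_0)\le I+1$. We claim that there is a point $z_1$ with
\begin{equation}\label{eq:z1}
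r(z_1)\ge L-1,\qquad \Htil_v(z_1)\le I+1+6L .
\end{equation}
If $r(z_0)\ge L-1$, take $z_1=z_0$. Otherwise the minimum principle provides a point $z_1$ with $r(z_1)=L-1$ and
\[
\Htil_v(z_1)-3\varphi_0(z_1)\le\Htil_v(z_0)-3\varphi_0(z_0)\le I+1 .
\]
Since $\varphi_0(z_1)\le2L$, this proves \eqref{eq:z1}.

Choose $a\in A$ within distance $2$ of $z_1$. Applying Lemma \ref{lem:harnack} to the nonnegative function $\Htil_v-I$, and using \eqref{eq:lap} and \eqref{eq:z1}, we get
\[
\Htil_v(a)-I\le C_0(1+6L+C_1m).
\]
Now pass to the word $va$. By Lemma \ref{lem:H}(3),
\[
\Htil_{va}(0)=H_{va}(0)=\Htil_v(a)+q(0)+2\log(1/\delta).
\]
The left side is at least $I$. With \eqref{eq:param}, \eqref{eq:q}, and \eqref{eq:m}, we conclude that
\begin{align*}
0&\le(420\,C_0-2m+4)\log(1/\delta)+C_0(1+C_1m)\\
&\le-2\log(1/\delta)+C_0(1+C_1m).
\end{align*}
The constants $C_0$, $C_1$, and $m$ depend neither on $\delta$ nor on $\Omega$. So if $\delta$ is fixed small enough at the outset, this inequality is false, and every holomorphic $2$-form of bounded length on $M$ has a zero.

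The remaining assertions follow from Lemma \ref{lem:bounded}. That lemma shows that every square-integrable holomorphic $2$-form on $M$ has a zero. It also shows that $df_1\wedge df_2$ has a zero whenever $f_1$ and $f_2$ are bounded and holomorphic, so $M$ has no bounded holomorphic coordinates. Finally, a biholomorphism from $M$ onto a domain of finite volume in $\bC^2$ would pull back $dz^1\wedge dz^2$ to a square-integrable holomorphic $2$-form without zeros. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
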